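\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\cK}{{\cal K}}
\newcommand{\E}{\mathbb{E}}

\title{Critical behaviour of a 3D Ising-like system without the potential averaging:
An exact bound on the wave-vector correction and on the exponent $\eta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A one-component spin system on the simple cubic lattice is considered for any
ferromagnetic potential that does not increase with distance and has a finite second
moment. The main example is $A\exp(-r/b)$. Fluctuations multiply the $k^2$ term of the
inverse structure factor by a factor whose growth near $T_\mathrm{c}$ produces the
exponent $\eta$. The collective variables method estimates this factor in the $\rho^4$
and $\rho^6$ approximations. Here, an explicit upper bound on it is proved for the
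lattice system itself, at every $T>T_\mathrm{c}$, with an optimal leading term.
It follows that $\eta\leqslant1/2$ if this exponent exists. A summed form of this
estimate holds without that assumption, uniformly in $b$, and changes its form at the
Ginzburg length $b^4$. The value $1/2$ was known for the nearest-neighbour model,
where its derivation uses reflection positivity. The present proof does not need this
property, which the exponential potential lacks. The positivity of $\eta$ is not
established.

\medskip\noindent PACS: 05.50.+q, 64.60.F-, 75.10.Hk
\end{abstract}

\section{Method}

In the collective variables (CV) method~\cite{yu}, the modes of the spin density are
integrated out layer by layer in the wave vector, with the division parameter $s$.
If the Fourier transform of the potential is averaged in each layer, the coefficient of
$k^2$ is not renormalized and $\eta=0$. Pylyuk and Ulyak~\cite{pu} included the
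correction for this averaging in the $\rho^6$ model. In their calculation, the $m$th
layer multiplies the coefficient by $1+\alpha'_m$, and $\eta=\alpha^{\prime(0)}/\ln s$,
where $\alpha^{\prime(0)}$ is the fixed-point value of $\alpha'_m$. The fluctuation
distribution is truncated at the sixth power, the correction is linearized, and only
the lowest term of the correction operator is kept. The error of these steps is unknown.

We shall work with the quantity that the product $\prod_m(1+\alpha'_m)$ approximates,
and bound it without any truncation. The lattice is folded along a mirror plane.
The part of the correlation function that is odd under the reflection then becomes
the average correlation function of an Ising system in a random domain. A comparison
inequality of the Simon--Lieb type~\cite{sl} is applied to this domain.

The use of such a domain is due to Duminil-Copin and Panis~\cite{dp}. It rests on the
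folded currents of~\cite{adtw}, and the sum and difference variables used below go back
to~\cite{leb,mms}. Two steps are added here. First, the bonds of arbitrary length that
cross the mirror are included. Second, the inequality is summed over lattice planes
with a weight linear in the distance to the mirror. This sum can be evaluated in closed
form. It replaces the gradient estimate of~\cite{dp}, which requires reflection
positivity, and it retains all the constants.

\section{The setup}

We study the system considered in~\cite{pu}, with the potential
\begin{equation}
\Phi(r)=A\exp(-r/b),
\label{exp}
\end{equation}
and, more generally, with any potential satisfying the conditions of section~3.
The information available on $\eta$ is collected in table~\ref{t1}.

\begin{table}[htbp]
\caption{Estimates and bounds for $\eta$ in three dimensions. The bounds refer to
the case when the exponent exists.}
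\label{t1}
\begin{center}
\begin{tabular}{|lll|}
\hline
Approach & System & Result \\
\hline\hline
CV, $\rho^4$ model, $s=4$ (see~\cite{pu}) & potential (\ref{exp}) & $\eta\approx0.024$ \\
Conformal bootstrap~\cite{kos} & conformal theory & $\eta=0.0362978(20)$ \\
Proof~\cite{fss,dp} & nearest neighbours & $0\leqslant\eta\leqslant1/2$ \\
Simon--Lieb argument~\cite{sl} & potential (\ref{exp}) & $\eta\leqslant1$ \\
Proof given here & potential (\ref{exp}) & $\eta\leqslant1/2$ \\
\hline
\end{tabular}
\end{center}
\end{table}

The bootstrap value assumes a conformally invariant scaling limit. So does the
certified interval $0.011<\eta<0.080$ of Reehorst~\cite{ree}, which also involves
assumptions on the spectrum. For the nearest-neighbour model, more is now known than
the table shows. Li, Mei and Xia~\cite{lmx} note an estimate of the form (\ref{U})
below, with unspecified constants. They also quote a bound on the bubble diagram, due
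to Huang and to Chang, Liu, Ma and Xu, which excludes $\eta=1/2$.

The proofs in~\cite{fss,dp,lmx} use reflection positivity. The standard criterion for
it~\cite{fils} requires the sum of $\Phi$ over a lattice plane at the distance $j$ to
be a positive mixture of exponentials in $j$. For the potential (\ref{exp}), this sum
behaves as $j\exp(-j/b)$, so the criterion fails for every $b$. To our knowledge, no
bound better than $\eta\leqslant1$ has been published for this potential.

The aim of the paper is to prove the inequality (\ref{main}) for the renormalization
factor and to deduce from it the estimate (\ref{U}) at $T=T_\mathrm{c}$.

\section{Basic relations}

The spins $\sigma_x=\pm1$ occupy the sites of $\mathbb{Z}^3$, and the lattice period is
the unit of length. In zero field,
\begin{equation}
-\beta H=\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y,\qquad
J_{xy}=\beta\Phi(|x-y|)\quad(x\neq y),\qquad J_{xx}=0,
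\end{equation}
where each pair is counted once. We assume that $\Phi(r)$ is non-negative and
non-increasing for $r\geqslant1$, that $\Phi(1)>0$, and that
$\sum_{x\neq0}|x|^2\Phi(|x|)<\infty$.

Let $G_\Lambda(x,y)$ be the pair correlation function in a finite region $\Lambda$ with
free boundaries. By the Griffiths inequalities~\cite{gr}, it is non-negative and
non-decreasing in each coupling. Hence, it increases with $\Lambda$ to a limit $G(x,y)$
having the symmetry of the lattice. We put
\begin{gather}
g(n)=G(0,ne_1),\qquad \chi=\sum_xG(0,x),\qquad \mu=\sum_xx_1^2G(0,x),\nonumber\\
J_0=\sum_xJ_{0x}=\beta\tilde\Phi(0),\qquad J_2=\sum_xx_1^2J_{0x}.
\end{gather}
The point $\beta_\mathrm{c}$ is the supremum of those $\beta$ for which $\chi<\infty$.
It is finite and coincides with the onset of magnetization~\cite{abf}.

For $\beta<\beta_\mathrm{c}$, we shall see that $\mu<\infty$. The Fourier transform of
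$G$ then satisfies
\begin{equation}
\frac1{\tilde G(k)}=\frac1\chi+\frac12\Pi J_2k^2+o(k^2),\qquad
\Pi=\frac{\mu}{\chi^2J_2}\,.
\label{Pi}
\end{equation}
For the potential (\ref{exp}) with large $b$, the term $J_2k^2/2$ is the term
$2b^2\beta\tilde\Phi(0)k^2$ of the initial CV distribution. Thus, $\Pi$ is the exact
counterpart of $\prod_m(1+\alpha'_m)$, and the potential averaging amounts to setting
$\Pi=1$. This identification is not used in the proofs.

We need the following form of the Simon--Lieb inequality (for closely related forms,
see~\cite{dt,dmps}). If $0\leqslant J'_{uv}\leqslant J_{uv}$ for all pairs, and
$G'_\Lambda$ refers to the couplings $J'$, then
\begin{equation}
G_\Lambda(x,w)\leqslant G'_\Lambda(x,w)+
\sum_{u,v\in\Lambda}G'_\Lambda(x,u)\,(J-J')_{uv}\,G_\Lambda(v,w).
\label{SL}
\end{equation}

To prove it, split each bond into a primed bond of strength $J'$ and a doubly primed
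bond of strength $J''=J-J'$. A current $\mathbf n$ assigns to each bond $e$ a number
$n_e\geqslant0$ of lines and has the weight $p(\mathbf n)=\prod_eJ_e^{n_e}/n_e!$.
Its sources $\partial\mathbf n$ are the sites of odd degree. Let $Z(B)$ be the total
weight of currents with the sources $B$, and let $Z'(B)$ be the same sum over currents
$\mathbf n'$ on the primed bonds alone. We write $xw$ for $\{x\}\triangle\{w\}$, so that
$G_\Lambda(x,w)=Z(xw)/Z(\emptyset)$. The switching lemma (see, for example, \cite{ads})
gives
\begin{equation}
Z(B)\,Z'(xu)=\sum_{\partial\mathbf n=B\triangle xu,\ \partial\mathbf n'=\emptyset}
p(\mathbf n)p(\mathbf n')\,\mathbf 1[x\leftrightarrow u],
\label{sw}
\end{equation}
where $x\leftrightarrow u$ denotes a connection by primed lines of
$\mathbf n+\mathbf n'$. Indeed, for a fixed total current, $\mathbf n'$ is a choice of a
subset of the primed lines. The symmetric difference with a fixed primed path from $x$
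to $u$ is a bijection between the choices on the two sides.

Taking $B=\emptyset$ and $u=w$ in (\ref{sw}), we see that
$Z(xw)Z'(\emptyset)-Z(\emptyset)Z'(xw)$ is the weight of the pairs with
$\partial\mathbf n=xw$, $\partial\mathbf n'=\emptyset$ and $x\not\leftrightarrow w$.
In such a pair, $\mathbf n$ contains a path from $x$ to $w$. This path leaves the primed
cluster of $x$ along a doubly primed line. Therefore,
\[
\mathbf 1[x\not\leftrightarrow w]\leqslant\sum_{u,v}n''_{uv}\,\mathbf 1[x\leftrightarrow u].
\]
Lowering $n''_{uv}$ by one replaces the factor $n''_{uv}$ by $J''_{uv}$ and changes the
sources to $xw\triangle uv$. By (\ref{sw}) with $B=vw$, the term $(u,v)$ contributes
$J''_{uv}Z(vw)Z'(xu)$. Division by $Z(\emptyset)Z'(\emptyset)$ gives (\ref{SL}).

Let us take $J'=(\beta'/\beta)J$ with $\beta'<\beta$, sum (\ref{SL}) over $w$ and
maximize over $x$. We find that $\chi(\beta)$ is finite whenever
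$(\beta-\beta')\tilde\Phi(0)\chi(\beta')<1$, and that
\begin{equation}
0\leqslant\frac1{\chi(\beta')}-\frac1{\chi(\beta)}\leqslant(\beta-\beta')\tilde\Phi(0),
\qquad
\chi(\beta)\geqslant\frac1{(\beta_\mathrm{c}-\beta)\tilde\Phi(0)}
\label{cont}
\end{equation}
for $\beta<\beta_\mathrm{c}$. Thus, $\chi$ is continuous on $[0,\beta_\mathrm{c})$ and
diverges at $\beta_\mathrm{c}$. Since all its terms are non-decreasing in $\beta$, each
$G(0,x)$ is continuous on this interval as well.

\section{Partition function of the folded system}

Let $\bar x=(1-x_1,x_2,x_3)$ be the mirror image of $x$. We take a box $\Lambda$
symmetric under this reflection and denote by $\Lambda_+$ its half $x_1\geqslant1$.
For $x,y\in\Lambda_+$, define
\begin{equation}
M_{xy}=J_{x\bar y},\qquad L_{xy}=J_{xy}-M_{xy},\qquad
s_x=\frac{\sigma_x+\sigma_{\bar x}}2,\qquad t_x=\frac{\sigma_x-\sigma_{\bar x}}2\,.
\end{equation}
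Both matrices are symmetric. Since $|x-\bar y|\geqslant|x-y|$, we have
$L_{xy}\geqslant0$ for $x\neq y$. This is where the monotonicity of $\Phi$ enters.
Each site is either of the $s$ type ($s_x=\pm1$, $t_x=0$) or of the $t$ type
($s_x=0$, $t_x=\pm1$). Up to an additive constant,
\begin{equation}
-\beta H=\sum_{\{x,y\}\subset\Lambda_+}
\bigl[2L_{xy}(s_xs_y+t_xt_y)+4M_{xy}s_xs_y\bigr]+\sum_{x\in\Lambda_+}2M_{xx}s_x^2 .
\label{fold}
\end{equation}

We expand the exponential of each term in its Taylor series. The partition function
becomes an absolutely convergent sum over diagrams on $\Lambda_+$. A factor
$2L_{xy}(s_xs_y+t_xt_y)$ will be called an inner line. A factor $4M_{xy}s_xs_y$ or
$2M_{xx}s_x^2$ will be called a bridge.

The sum over spins factorizes over the connected components of a diagram. An inner line
vanishes unless its ends are of the same type, and a bridge vanishes unless its ends are
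of the $s$ type. Hence, all sites of a component have the same type, and a component
containing a bridge is of the $s$ type. The sum over the signs in a component is either
zero or positive, also in the presence of additional factors $t_x$. In particular, the
diagrams have non-negative weights and define a probability distribution, with the
average $\E$.

Let $\cK$ be the union of the components containing a bridge, and let
$S=\Lambda_+\setminus\cK$. For a given $\cK$, the diagram on $S$ consists of arbitrary
inner lines with both ends in $S$. Their summation yields
\[
\exp\sum_{\{x,y\}\subset S}L_{xy}\left(\sigma_x\sigma_y+\sigma_{\bar x}\sigma_{\bar y}\right).
\]
This is the weight of two independent Ising systems on $S$ with the couplings $L$.
We denote the correlation function of one of them by $G_S(x,y)$ and set it equal to
zero unless $x,y\in S$.

Now insert the factor $2t_xt_y$. It vanishes if $x$ or $y$ belongs to $\cK$, and
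otherwise its average over the two systems is $G_S(x,y)$. In the original variables, its
average is $G_\Lambda(x,y)-G_\Lambda(x,\bar y)$. Therefore,
\begin{equation}
D_\Lambda(x,y)\equiv G_\Lambda(x,y)-G_\Lambda(x,\bar y)=\E\,G_S(x,y)\geqslant0 .
\label{D}
\end{equation}
The case $x=y=v$ gives
\begin{equation}
\E\,\mathbf 1[v\in\cK]=G_\Lambda(v,\bar v).
\label{K}
\end{equation}

We also have
\begin{equation}
\E\bigl\{G_S(x,u)\,\mathbf 1[v\in\cK]\bigr\}\leqslant D_\Lambda(x,u)\,G_\Lambda(v,\bar v).
\label{neg}
\end{equation}
Indeed, the left-hand side is the normalized sum of the diagrams with the insertion
$2t_xt_u$ and with $v\in\cK$. Fix the component $C$ of $x$, together with its lines.
Its weight is non-negative. The weight is zero unless $C$ has no bridge and, by the
reversal of all signs in $C$, unless $u\in C$. If $v\in C$, the condition $v\in\cK$
fails. The rest of the diagram is an unrestricted diagram on $\Lambda_+\setminus C$,
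that is, a diagram of the original system in $\Lambda\setminus(C\cup\bar C)$.
For $v\notin C$, relation (\ref{K}) applies to this smaller symmetric system and shows
that the condition $v\in\cK$ multiplies the weight by
$G_{\Lambda\setminus(C\cup\bar C)}(v,\bar v)\leqslant G_\Lambda(v,\bar v)$.
The sum over $C$ without this factor is $D_\Lambda(x,u)$, which proves (\ref{neg}).

The inequality $D_\Lambda\geqslant0$ holds for every mirror that maps the lattice onto
itself. The sites lying on the mirror have $t=0$ and are included in $\cK$, their bonds
being counted as bridges. The mirrors normal to the axes show that $G(0,x)$ is
non-increasing in each $|x_i|$. The diagonal mirrors show that
$G(0,x+e_1-e_2)\leqslant G(0,x)$ for $x_1\geqslant x_2$. Together, these give the known
inequalities~\cite{mms}
\begin{equation}
g(|x|_1)\leqslant G(0,x)\leqslant g(|x|_\infty).
\label{MMS}
\end{equation}

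Let $\beta<\beta_\mathrm{c}$. For a fixed $S$, we apply (\ref{SL}) with $J'=L$ on the
pairs inside $S$ and $J'=0$ on all other pairs. For $u\in S$, the removed couplings add
up to
\begin{equation}
\sum_{v\in\Lambda}(J-J')_{uv}=2\sum_{v\in\Lambda_+}M_{uv}-M_{uu}
+\sum_{v\in\Lambda_+\setminus\{u\}}L_{uv}\,\mathbf 1[v\in\cK].
\end{equation}
One sum of $M_{uv}$ comes from the bonds crossing the mirror. The other, without its
diagonal term, comes from the replacement of $J$ by $L$.

We sum (\ref{SL}) over $w$, use $\sum_wG_\Lambda(v,w)\leqslant\chi$ on the right,
multiply by $\mathbf 1[x\in S]$ and average with the help of (\ref{D})--(\ref{neg}).
We also use $-M_{uu}\leqslant L_{uu}G_\Lambda(u,\bar u)$, which holds because
$L_{uu}=-M_{uu}$. The limit $\Lambda\uparrow\mathbb Z^3$ can be taken term by term,
since $0\leqslant D_\Lambda\leqslant G$ and both $G$ and $J$ are summable. The result is
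\begin{gather}
\chi\,[1-G(x,\bar x)]\leqslant\sum_uD(x,u)+\chi\sum_uD(x,u)V(u),
\label{key}\\
V(u)=2\sum_vM_{uv}+\sum_v(J_{uv}-M_{uv})\,G(v,\bar v)\geqslant0 .
\label{V}
\end{gather}
Here, $D(x,u)=G(x,u)-G(x,\bar u)$, and all sites belong to the half-space
$x_1\geqslant1$.

\section{Analysis of the plane sums. Critical exponent $\eta$}

The distances from the sites to the mirror are positive half-integers, which we denote
by $a$, $l$ and $l'$. We introduce the even functions
\begin{equation}
F(j)=\sum_{y:\,y_1=j}G(0,y),\qquad I(j)=\sum_{y:\,y_1=j}J_{0y}.
\end{equation}
If $x$ lies at the distance $a$, then $G(x,\bar x)=g(2a)$, and the sum of $D(x,u)$ over
the plane at the distance $l$ is $F(a-l)-F(a+l)$. Consequently,
$\sum_uD(x,u)=\chi-2\sum_{j>a}F(j)$. Relations (\ref{key}) and (\ref{V}) become
\begin{gather}
2\sum_{j>a}F(j)\leqslant\chi\,g(2a)+\chi\sum_l\,[F(a-l)-F(a+l)]\,V(l),
\label{one}\\
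V(l)=2\sum_{j>l}I(j)+\sum_{l'}\,[I(l-l')-I(l+l')]\,g(2l').
\label{Vl}
\end{gather}

Two elementary formulas allow us to sum these relations. The first is
$\sum_{0<a<j}a=j^2/2$ for a positive integer $j$. The second holds for any even,
non-negative and summable function $f$ on the integers and any positive integer $N$:
\begin{equation}
\sum_{0<a<N}a\,[f(a-l)-f(a+l)]=\sum_{j:\,|j+l|<N}(j+l)f(j)\leqslant l\sum_jf(j).
\label{lin}
\end{equation}
The last step is valid because the range of $j$ is centred at $-l<0$, so that the sum of
$jf(j)$ over it is not positive.

We multiply (\ref{one}) by $a$, sum over $a<N$, apply (\ref{lin}) with $f=F$, and let
$N\to\infty$. Since $V\geqslant0$, this gives
\begin{equation}
\frac\mu2\leqslant\frac{\chi W}2+\chi^2\sum_llV(l),\qquad
W=\sum_{n=1,3,5,\ldots}n\,g(n).
\end{equation}
The same two formulas, now with $f=I$, yield
$\sum_llV(l)\leqslant(J_2+J_0W)/2$. Thus, for every $0<\beta<\beta_\mathrm{c}$,
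\begin{equation}
\boxed{\ \Pi=\frac{\mu}{\chi^2J_2}\leqslant1+\frac{J_0+\chi^{-1}}{J_2}
\sum_{n=1,3,5,\ldots}n\,g(n).\ }
\label{main}
\end{equation}
This is the main result of the paper. The unity on the right is the value obtained by
the potential averaging. The second term bounds the entire correction to it.

There are $4j^2+2$ sites with $|x|_1=j$. Hence, by (\ref{MMS}),
\begin{equation}
\sum_{j>n}j\,g(j)\leqslant\frac1{4n}\sum_{|x|_1>n}G(0,x)\leqslant\frac{\chi}{4n}\,,
\label{tail}
\end{equation}
so that $W$ and $\mu$ are finite.

The unity in (\ref{main}) cannot be replaced by a smaller constant. As $\beta\to0$, we
have $\Pi\to1$, while the second term tends to
$\sum_{n\ \mathrm{odd}}n\Phi(n)\big/\sum_xx_1^2\Phi(|x|)$. For the potential
(\ref{exp}), this ratio is of the order of $b^{-3}$ and can be made arbitrarily small.

Let us pass to the critical point. In formulas (\ref{P})--(\ref{bub}), the quantities
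$J_0$ and $J_2$ are taken at $\beta_\mathrm{c}$, and the subscript c marks the
correlation function at this point. For an integer $n\geqslant1$, we define
\begin{equation}
U(n)=\sum_{j=1}^nj\,g_\mathrm{c}(j),\qquad P(n)=U(n)+\frac1{26n}\,.
\label{P}
\end{equation}
The fraction of $\chi$ contributed by the cube $|x|_\infty\leqslant n$ equals one at
$\beta=0$. By (\ref{cont}), it is continuous and tends to zero as
$\beta\uparrow\beta_\mathrm{c}$. We choose $\beta<\beta_\mathrm{c}$ at which this
fraction is $1/2$. Then $\chi\geqslant2$, and the following three estimates hold:
\begin{align}
\mu&=\frac13\sum_x|x|^2G(0,x)\geqslant\frac{n^2\chi}6\,,\nonumber\\
\chi&\leqslant2\Bigl[1+\sum_{j=1}^n(24j^2+2)\,g_\mathrm{c}(j)\Bigr]\leqslant52\,nP(n),
\nonumber\\
W&\leqslant U(n)+\frac\chi{4n}\leqslant14P(n).
\end{align}
The second of them follows from $G\leqslant G_\mathrm{c}$ and (\ref{MMS}), and the third
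from (\ref{tail}). The moments of $J$ increase with $\beta$, so (\ref{main}) gives
$\mu/\chi\leqslant\chi\,[J_2+(J_0+\frac12)W]$. Substituting the three estimates, we
obtain
\begin{equation}
P(n)\,\bigl[J_2+7(2J_0+1)P(n)\bigr]\geqslant\frac n{312}\,.
\end{equation}
At least one of the two terms on the left is not less than $n/624$. Therefore, for all
$n\geqslant1$,
\begin{equation}
\sum_{j=1}^nj\,g_\mathrm{c}(j)\geqslant
\min\left\{\frac n{624J_2}\,,\ \kappa\sqrt n\right\}-\frac1{26n}\,,\qquad
\kappa=\frac1{\sqrt{4368\,(2J_0+1)}}\,.
\label{U}
\end{equation}

If $g_\mathrm{c}(j)\leqslant Kj^{-3/2}$ for all large $j$, the left-hand side of
(\ref{U}) is at most $2K\sqrt n+O(1)$. Hence,
\begin{equation}
\limsup_{n\to\infty}n^{3/2}g_\mathrm{c}(n)\geqslant\kappa/2 .
\end{equation}
In particular, if $g_\mathrm{c}(n)=n^{-1-\eta+o(1)}$, then
\begin{equation}
\eta\leqslant\frac12\,.
\label{eta}
\end{equation}

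Combining (\ref{MMS}), Hardy's inequality
$\sum_{n\leqslant N}[U(n)/n]^2\leqslant4\sum_{j\leqslant N}[jg_\mathrm{c}(j)]^2$
and (\ref{U}), we also find
\begin{equation}
\sum_{|x|_1\leqslant N}G_\mathrm{c}^2(0,x)\geqslant\sum_{n\leqslant N}\frac{U^2(n)}{n^2}
\geqslant[\kappa^2-o(1)]\ln N .
\label{bub}
\end{equation}
Thus, the bubble diagram diverges. Its finiteness, which is the usual sufficient
condition for mean-field behaviour, fails for every potential of the class considered,
however large its radius.

The dependence on the microscopic parameter $b\geqslant1$ of the potential (\ref{exp})
can be read off from (\ref{U}). The ratio $J_2/J_0$ is of the order of $b^2$. The
critical value of $J_0$ is bounded uniformly in $b$, for the following reason. The Ising
correlation is not less than the connection probability in independent bond percolation
with the probabilities $\tanh J_{xy}$~\cite{accn}. The latter model contains percolation
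with equal probabilities for all bonds of length at most $b$, whose critical mean number
of bonds per site tends to one as $b\to\infty$~\cite{pen}. For bounded $b$, the
comparison with the nearest-neighbour model suffices. Consequently, there are positive
constants $C_1$ and $C_2$, independent of $A$ and $b$, such that
\begin{equation}
\sum_{j=1}^nj\,g_\mathrm{c}(j)\geqslant C_1\frac n{b^2}
\left(1+\frac n{b^4}\right)^{-1/2}\qquad\text{for } n\geqslant C_2b .
\label{gin}
\end{equation}
The Ornstein--Zernike function $g_\mathrm{c}(j)=1/(2\pi J_2j)$, which corresponds to
$\Pi=1$, gives the order $n/b^2$ for this sum. Up to the Ginzburg length $b^4$, the
correction for the potential averaging can therefore reduce the sum only by a bounded
factor. Beyond this length, the factor is at most of the order of $(n/b^4)^{1/2}$.

Finally, (\ref{main}) relates the correlation length $\xi=(\mu/\chi)^{1/2}$ to the
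susceptibility above $T_\mathrm{c}$. Using $g\leqslant1$ and (\ref{tail}) with
$n=\lceil\chi^{1/3}\rceil$, we get
$W\leqslant(n+1)^2/4+\chi/(4n)\leqslant\frac52\chi^{2/3}$. Hence,
\begin{equation}
\xi^2\leqslant J_2\chi+\frac52\,(1+J_0\chi)\,\chi^{2/3}.
\end{equation}
If the exponents $\nu$ and $\gamma$ exist, they satisfy $\nu\leqslant5\gamma/6$.
No scaling relation is assumed here.

\section{Discussion and conclusions}

In~\cite{pu}, the renormalization of the $k^2$ term was calculated for the sextic
fluctuation distribution, in the linear approximation and without an estimate of the
error. The inequality (\ref{main}) concerns the same renormalization in the original
lattice system. It includes the non-Gaussian terms of all orders and the full dependence
of the potential on the wave vector, and it does not contain the division parameter $s$.

For the exponential potential, the bound on $\eta$ is lowered from $1$ to $1/2$. The
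estimate (\ref{U}) does not presuppose the existence of the exponent, and (\ref{gin})
shows how the bound depends on the interaction radius. The CV value $\eta\approx0.024$
is consistent with these results.

The bound of Duminil-Copin and Panis~\cite{dp} is thereby freed from reflection
positivity and extended to all non-increasing potentials with a finite second moment.
The inequality (\ref{main}), with its explicit coefficients, appears to be new for the
nearest-neighbour model as well.

The results fall short of a calculation of $\eta$. They bound the correction from above
only, so the statement $\eta\neq0$ of~\cite{pu} is not proved here. The value $1/2$ is
far from the numerical estimates in table~\ref{t1}. For the nearest-neighbour model, the
consequences (\ref{eta}) and (\ref{bub}) are weaker than the results quoted
in~\cite{lmx}. The gain in the exponent concerns the potentials without reflection
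positivity, including the one for which the CV calculation was made.

The derivation of (\ref{main}) does not depend on the dimension of the lattice. It does
use the positivity of the diagram weights for a one-component spin, and an extension to
an $n$-component order parameter would require a substitute for this property.

\begin{thebibliography}{99}
\bibitem{yu} Yukhnovskii I.R., Phase Transitions of the Second Order. Collective
Variables Method, World Scientific, Singapore, 1987.
\bibitem{pu} Pylyuk I.V., Ulyak M.V., Condens. Matter Phys., 2012, \textbf{15}, 43006.
\bibitem{sl} Simon B., Commun. Math. Phys., 1980, \textbf{77}, 111;
Lieb E.H., ibid., 127.
\bibitem{dp} Duminil-Copin H., Panis R., New lower bounds for the (near) critical Ising
and $\varphi^4$ models' two-point functions, arXiv:2404.05700.
\bibitem{adtw} Aizenman M., Duminil-Copin H., Tassion V., Warzel S., Invent. Math., 2019,
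\textbf{216}, 661.
\bibitem{leb} Lebowitz J.L., Commun. Math. Phys., 1974, \textbf{35}, 87.
\bibitem{mms} Messager A., Miracle-Sol\'e S., J. Stat. Phys., 1977, \textbf{17}, 245;
Hegerfeldt G.C., Commun. Math. Phys., 1977, \textbf{57}, 259.
\bibitem{kos} Kos F., Poland D., Simmons-Duffin D., Vichi A., J. High Energy Phys., 2016,
No.~08, 036.
\bibitem{fss} Fr\"ohlich J., Simon B., Spencer T., Commun. Math. Phys., 1976,
\textbf{50}, 79.
\bibitem{ree} Reehorst M., Region bounds, error margins and certified positivity in the
numerical conformal bootstrap, arXiv:2610.20701.
\bibitem{lmx} Li X., Mei W., Xia A., Scaling relations for the three-dimensional Ising
model, arXiv:2612.27027.
\bibitem{fils} Fr\"ohlich J., Israel R., Lieb E.H., Simon B., Commun. Math. Phys., 1978,
\textbf{62}, 1.
\bibitem{gr} Griffiths R.B., J. Math. Phys., 1967, \textbf{8}, 478.
\bibitem{abf} Aizenman M., Barsky D.J., Fern\'andez R., J. Stat. Phys., 1987,
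\textbf{47}, 343.
\bibitem{dt} Duminil-Copin H., Tassion V., Commun. Math. Phys., 2016, \textbf{343}, 725.
\bibitem{dmps} Duminil-Copin H., Markar A., Panis R., Slade G., A random walk approach to
high-dimensional critical phenomena, arXiv:2605.21438.
\bibitem{ads} Aizenman M., Duminil-Copin H., Sidoravicius V., Commun. Math. Phys., 2015,
\textbf{334}, 719.
\bibitem{accn} Aizenman M., Chayes J.T., Chayes L., Newman C.M., J. Stat. Phys., 1988,
\textbf{50}, 1.
\bibitem{pen} Penrose M.D., Ann. Appl. Probab., 1993, \textbf{3}, 253.
\end{thebibliography}

\end{document}
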